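\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BG}{\mathbb G}
\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CX}{\mathcal X}
\newcommand{\CO}{\mathcal O}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}

\title{Springer's theorem fails for groups of inner type}
\author{Claude}
\date{Autonomous unpublished manuscript}

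\begin{document}

\begin{abstract}
We show that a projective homogeneous variety under a group of inner type can have a zero-cycle of degree one and no rational point. The group is of type $E_8$, and the field can be $\BQ(t)$, $\BQ_p(t)$ or $\BC(x,y,t)$. Over $\BQ_p(t)$, this anisotropic group becomes isotropic over an extension of every degree $n\geq 2$. Among strongly inner forms over $\BQ_p((t))$, we prove that there are no other examples.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a semisimple group over a field $K$ and let $X$ be a projective homogeneous variety under $G$. Springer \cite{Sp52} proved that a quadric with a closed point of odd degree has a rational point. The question whether every such $X$ with a zero-cycle of degree one has a rational point goes back to Veisfeiler \cite{Ve69}.

Florence \cite{Fl04} gave counterexamples to the corresponding statement for non-projective homogeneous spaces. Parimala \cite{Pa05} then found a projective counterexample over a Laurent series field over a $p$-adic field. Her group is unitary, so it is of outer type, and one of her two closed points is defined over the quadratic extension that makes the group inner.

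For groups of inner type, the results known to us are positive. They include quadrics, generalized Severi--Brauer varieties, and hermitian forms over quaternion algebras with an involution of the first kind \cite{PSS01}. This leaves the following question.

\begin{ques}\label{ques}
Let $G$ be an absolutely almost simple group of inner type over $K$.
\begin{enumerate}
\item Does a projective homogeneous $G$-variety with a zero-cycle of degree one have a rational point?
\item If $G$ is anisotropic, does it remain so over every finite extension whose degree is prime to the torsion primes of $G$, in the sense of \cite{Se95}?
\end{enumerate}
\end{ques}

Part (1) asks whether the Tits index of $G$ is the intersection of the Tits $p$-indices studied in \cite{DCG17}. We answer both parts in the negative.

Simple roots are numbered as in Bourbaki. For a set $\Theta$ of vertices of the Dynkin diagram, $X_\Theta$ denotes the variety of parabolic subgroups of the type obtained by deleting $\Theta$. Thus, in type $E_8$, the Levi subgroups attached to $X_{\{7,8\}}$ are of type $E_6$.

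\begin{thm}\label{thm-1}
Let $k$ be a field of characteristic zero that has a central division algebra of degree $6$. There is a group $G$ of type $E_8$ over $k(t)$ such that
\begin{enumerate}
\item $G$ is anisotropic over $k((t))$;
\item $X_{\{7,8\}}$ has points over $k(t^{1/2})$ and over $k(t^{1/3})$.
\end{enumerate}
Hence, for $\emptyset\neq\Theta\subset\{7,8\}$, the variety $X_\Theta$ has a zero-cycle of degree one and no rational point.
\end{thm}

For example, $k$ may be a number field, a $p$-adic field or $\BC(x,y)$. The degrees $2$ and $3$ are torsion primes of $E_8$, but the next result shows that one can move away from them. Recall that $k$ is \emph{large} if the rational points of a smooth connected $k$-variety are Zariski dense as soon as there is one \cite{Po96}. All $p$-adic fields and all Laurent series fields are large.

\begin{thm}\label{thm-2}
The group $G$ constructed for Theorem \ref{thm-1} has the following properties.
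\begin{enumerate}
\item For every sufficiently large $n$, it becomes isotropic over an extension of $k(t)$ of degree $n$.
\item If $k$ is large, then for every $n\geq2$ there is a rational function $\varphi\in k(x)$ of degree $n$ such that $G$ becomes isotropic over $k(x)$ after the substitution $t=\varphi(x)$.
\end{enumerate}
\end{thm}

The torsion primes of $E_8$ are $2$, $3$ and $5$. So the following corollary answers Question \ref{ques}(2).

\begin{cor}
For every prime $p$, there is an anisotropic group of type $E_8$ over $\BQ_p(t)$ that becomes isotropic over an extension of degree $7$.
\end{cor}

The example exists because the highest root of $E_8$ has a coefficient equal to $6$. No other coefficient of a highest root, in any type, has two prime factors. Our last result turns this observation into a classification. A group is \emph{strongly inner} if it is the twist of a split simply connected group $\mathbf G$ by a $\mathbf G$-torsor.

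\begin{thm}\label{thm-3}
Let $k$ be a $p$-adic field and let $G$ be a strongly inner, absolutely almost simple group over $k((t))$. Then $X_\Theta$ has a zero-cycle of degree one and no rational point if and only if $G$ is one of the groups $G(Q,A,t^{\pm1})$ of Section \ref{sec3}, with $Q$ and $A$ division algebras, and $\emptyset\neq\Theta\subset\{7,8\}$.
\end{thm}

The groups we use and the individual tools are classical. The groups come from Tits's construction \cite{Ti66a}. Producing anisotropic forms from vertices of the extended Dynkin diagram is the method of Bruhat and Tits \cite{BT87,Ti90}; see also the theory of loop torsors of Gille and Pianzola \cite{GP13}. Playing two primes against each other over a valued field is the idea behind the examples of Florence and Parimala. Theorem \ref{thm-2}(2) uses Koll\'ar's method of smoothing combs over large fields \cite{Ko99}. What we add are the conclusions above, which we have not found in the literature.

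Our method needs two primes. It says nothing about the isotropy of orthogonal or symplectic involutions under extensions of odd degree, a problem raised in \cite{BL90} and studied in \cite{PSS01,Ka13}.

Section \ref{sec2} contains a criterion for anisotropy and the facts we need about Tits's construction. Theorems \ref{thm-1}, \ref{thm-2} and \ref{thm-3} are proved in Sections \ref{sec3}, \ref{sec4} and \ref{sec5} respectively.

\section{Preliminaries}\label{sec2}

\subsection{Notations and conventions}
All fields have characteristic zero. A $p$-adic field is a finite extension of $\BQ_p$. We write $Z_G(-)$ for a centralizer in $G$.

Let $G$ be semisimple of inner type over $K$. Every $X_\Theta$ is then a smooth projective $K$-variety. It has a $K$-point if and only if all vertices in $\Theta$ are distinguished in the Tits index \cite{Ti66b}. Suppose that it has one. Then it contains an open cell isomorphic to an affine space over $K$. Since $G(K)$ is Zariski dense in $G$, any finite set of $K$-points lies in a translate of this cell.

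\subsection{Twisting by a uniformizer}
Let $G_0$ be a semisimple $k$-group of inner type and let $\lambda\colon\mu_m\to G_0^{\mathrm{ad}}$ be a homomorphism. We denote by $G_0(\lambda,t)$ the twist of $G_0$, through $\lambda$, by the $\mu_m$-torsor $s^m=t$. It is defined over $k[t,t^{-1}]$. It contains the base change of $Z_{G_0}(\lambda)$, on which $\mu_m$ acts trivially.

The following lemma is a standard case of Bruhat--Tits theory. We give a direct proof.

\begin{lem}\label{lem-anis}
If $H=Z_{G_0}(\lambda)^\circ$ is semisimple and anisotropic over $k$, then $G_0(\lambda,t)$ is anisotropic over $k((t))$.
\end{lem}

\begin{proof}
We may assume that $G_0$ is adjoint. Let $Y$ be a variety of parabolic subgroups of $G_0$. A $k((t))$-point of the twist of $Y$ is a $\mu_m$-equivariant morphism $\Spec k((s))\to Y$. Since $Y$ is proper, it extends equivariantly to $\Spec k[[s]]$. The image of the closed point is a $\mu_m$-fixed $k$-point of $Y$. This is a parabolic $k$-subgroup $P$ that is normalized by $\lambda(\mu_m)$, and therefore contains it.

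Over $\bar k$, the group $\lambda(\mu_m)$ is generated by one semisimple element, so it lies in a maximal torus $T$ of $P$. Then $T\subset H$, and $P$ is the parabolic subgroup attached to a cocharacter $\nu$ of $T$. Hence $P\cap H$ is the parabolic subgroup of $H$ attached to $\nu$. It is defined over $k$ and $H$ is anisotropic, so $P\cap H=H$. Thus $\nu$ is central in $H$. As $H$ is semisimple, $\nu$ is trivial and $P=G_0$.
\end{proof}

\subsection{Tits's construction}
Let $C$ be an octonion algebra and $J$ an Albert algebra over a field $K$. Write $C^0$ and $J^0$ for their trace zero parts, of dimensions $7$ and $26$. Tits \cite{Ti66a} defines a Lie algebra of type $E_8$
\begin{equation}\label{eq-tits}
\mathfrak T(C,J)=\Der(C)\oplus(C^0\otimes J^0)\oplus\Der(J).
\end{equation}
Let $\mathrm T(C,J)$ be its automorphism group. It contains $\Aut(C)\times\Aut(J)$, of type $G_2\times F_4$, acting on \eqref{eq-tits} in the natural way. The construction commutes with base change and twisting, and it gives the split group when $C$ and $J$ are split.

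\begin{lem}\label{lem-iso}
If $C$ is split or $J$ is split, then the variety $X_{\{7,8\}}$ of $\mathrm T(C,J)$ has a $K$-point. If $C$ is split and $J$ is a division algebra, then $7$ and $8$ are the only distinguished vertices.
\end{lem}

\begin{proof}
Suppose that $C$ is split, and let $S$ be a split maximal torus of $\Aut(C)$. Its centralizer $L$ in $\mathrm T(C,J)$ is a Levi subgroup of a parabolic $K$-subgroup. The zero weight space of $S$ in $C^0$ is a line, so \eqref{eq-tits} gives
\[
\dim L=2+26+52=80.
\]
Thus $L$ has $72$ roots, forming a simply laced system of rank at most $6$. It is therefore of type $E_6$. The only subdiagram of this type is $\{1,\dots,6\}$, so $X_{\{7,8\}}(K)\neq\emptyset$.

The derived group of $L$ is the twist of the split $E_6$ by the $F_4$-torsor defining $J$. This is the isometry group of the cubic norm of $J$, which is anisotropic when $J$ is a division algebra \cite{Ti66b}. The second assertion follows.

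Suppose now that $J$ is split. A split maximal torus of $\Aut(J)$ has a zero weight space of dimension $2$ in $J^0$. Its centralizer has dimension $14+7\cdot2+4=32$. So it has $24$ roots, forming a simply laced system of rank at most $4$, and it is of type $D_4$. The only subdiagram of this type is $\{2,3,4,5\}$. Hence $1,6,7,8$ are distinguished.
\end{proof}

\section{Construction of the group and proof of Theorem \ref{thm-1}}\label{sec3}

Let $Q$ and $A$ be central simple $k$-algebras of degrees $2$ and $3$. For a nonzero element $c$ of an extension of $k$, let
\[
C(Q,c)=Q\oplus Q\qquad\text{and}\qquad J(A,c)=A\oplus A\oplus A
\]
be the Cayley--Dickson double and the first Tits construction; see \cite[\S33, \S39]{KMRT}. Each is split if $c$ is a reduced norm of the corresponding algebra, and is a division algebra otherwise. We define
\[
G(Q,A,c)=\mathrm T\bigl(C(Q,c),J(A,c)\bigr).
\]

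Put $C_0=C(Q,1)$, $J_0=J(A,1)$ and $G_0=G(Q,A,1)$. The decompositions above are gradings by $\BZ/2$ and $\BZ/3$. They define embeddings $\mu_2\subset\Aut(C_0)$ and $\mu_3\subset\Aut(J_0)$, with centralizers
\begin{equation}\label{eq-cent}
\begin{split}
Z_{\Aut(C_0)}(\mu_2)&\cong(\SL_1(Q)\times\SL_1(Q))/\mu_2,\\
Z_{\Aut(J_0)}(\mu_3)&\cong(\SL_1(A)\times\SL_1(A))/\mu_3.
\end{split}
\end{equation}
Twisting by the torsors of square roots and of cube roots of $t$ replaces the parameter $1$ by $t$, after inverting the embedding of $\mu_3$ if necessary. We obtain an embedding $\lambda\colon\mu_6\to G_0$ with image $\mu_2\times\mu_3$ such that
\begin{equation}\label{eq-twist}
G(Q,A,t)\cong G_0(\lambda,t).
\end{equation}

\begin{prop}\label{prop-cent}
The group $H=Z_{G_0}(\lambda)$ is connected, and is an inner form of type $A_5\times A_2\times A_1$. It is anisotropic if $Q$ and $A$ are division algebras.
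\end{prop}

\begin{proof}
Let $H_2=Z_{G_0}(\mu_2)$ and $H_3=Z_{G_0}(\mu_3)$. Over $\bar k$, each of $H$, $H_2$ and $H_3$ is the centralizer of a semisimple element in a simply connected group. So all three are connected.

The subspace of $C_0^0$ fixed by $\mu_2$ has dimension $3$, and the subspace of $J_0^0$ fixed by $\mu_3$ has dimension $8$. By \eqref{eq-tits} and \eqref{eq-cent},
\begin{align*}
\dim H_2&=6+3\cdot26+52=136,\\
\dim H_3&=14+7\cdot8+16=86,\\
\dim H&=6+3\cdot8+16=46.
\end{align*}
In $E_8$, the centralizer of an involution has dimension $120$ or $136$. The centralizer of an element of order $3$ has dimension $80$, $86$, $92$ or $134$. In each case the dimension determines the type. We find that $H_2$ is of type $E_7\times A_1$ and $H_3$ is of type $E_6\times A_2$.

Let $N_1\subset H_2$ and $N_2\subset H_3$ be the normal subgroups of types $A_1$ and $A_2$. The subgroup $\Aut(C_0)$ of $H_3$ is simple of dimension $14$, so it lies in the factor of type $E_6$. In particular $\mu_2$ lies in that factor, where its centralizer has dimension $46-8=38$. The centralizer of an involution in $E_6$ is of type $A_5\times A_1$, of dimension $38$, or of type $D_5\times T_1$, of dimension $46$. Hence $H$ is of type $A_5\times A_2\times A_1$.

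We next identify the two small factors. The group $N_2$ commutes with $\Aut(C_0)$, so \eqref{eq-tits} shows that it lies in $\Aut(J_0)$. It is a normal subgroup of $Z_{\Aut(J_0)}(\mu_3)$, and is thus isogenous to $\SL_1(A)$. In the same way, $\Aut(J_0)$ lies in the factor of type $E_7$ of $H_2$. Hence $N_1$ is a normal subgroup of $Z_{\Aut(C_0)}(\mu_2)$ and is isogenous to $\SL_1(Q)$. Both $N_1$ and $N_2$ lie in $H$ and are normal there.

When $Q$ and $A$ are split, $\lambda(\mu_6)$ lies in a split torus of the split group $G_0$, so $H$ is split. The general case is obtained by twisting with a torsor under $\PGL_2\times\PGL_3$. This group preserves the gradings, so it is a subgroup of the split $H$. Therefore $H$ is an inner form. Its factor of type $A_5$ is isogenous to $\SL_1(B)$ for a central simple $k$-algebra $B$ of degree $6$.

Up to the Weyl group, the root system of $H$ is obtained by deleting $\alpha_4$ from the extended diagram
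\[
\begin{array}{ccccccccccccccc}
\alpha_1&-&\alpha_3&-&\alpha_4&-&\alpha_5&-&\alpha_6&-&\alpha_7&-&\alpha_8&-&\alpha_0\\
&&&&|\\
&&&&\alpha_2
\end{array}
\]
The coefficient of $\alpha_4$ in the highest root is $6$. So the centre of $H$ has order $6$ and equals $\lambda(\mu_6)$. Let $V$ be the weight space of $\mu_6$ in the Lie algebra of $G_0$ that contains the root space of $\alpha_4$. It is an $H$-module defined over $k$. Its weight is a faithful character of $\mu_6$, so \eqref{eq-tits} gives $\dim V=4\cdot9=36$.

The root $\alpha_4$ is the weight of a lowest weight vector in $V$. It is joined to an end vertex of each of the three remaining components. Hence $V_{\bar k}$ is the tensor product of standard representations, or their duals, of dimensions $6$, $3$ and $2$. Since this representation is defined over $k$, its Tits algebra is split \cite{Ti71}. That is,
\[
\pm[B]\pm[A]+[Q]=0\quad\text{in }\mathrm{Br}(k).
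\]
If $Q$ and $A$ are division algebras, then $[B]$ has order $6$, so $B$ is a division algebra. All three factors of $H$ are then anisotropic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-1}]
Write the given division algebra as $Q\otimes A$, with $Q$ and $A$ division algebras of degrees $2$ and $3$. Let $G=G(Q,A,t)$. Assertion (1) follows from \eqref{eq-twist}, Proposition \ref{prop-cent} and Lemma \ref{lem-anis}.

The algebra $C(Q,t)$ splits over $k(t^{1/2})$, and $J(A,t)$ splits over $k(t^{1/3})$. So (2) follows from Lemma \ref{lem-iso}. The resulting zero-cycles have degrees $2$ and $3$, and their difference has degree one. Finally, $X_{\{7,8\}}$ maps to $X_\Theta$ for each $\Theta\subset\{7,8\}$.
\end{proof}

\section{Smoothing of combs and proof of Theorem \ref{thm-2}}\label{sec4}

Let $G=G(Q,A,t)$ be as above, let $X=X_{\{7,8\}}$ and put $d=\dim X$. Let $Y$ be the corresponding variety of $G_0$.

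By \eqref{eq-twist}, $X$ is the generic fibre of a smooth projective morphism $\CX^\circ\to\BG_m$ whose fibre over $1$ is $Y$. By resolution of singularities, it extends to a morphism $\pi\colon\CX\to\BP^1$, with $\CX$ smooth and projective over $k$ and $\pi^{-1}(\BG_m)=\CX^\circ$. A morphism $f\colon\BP^1\to\CX$ is \emph{free} if $f^*T_{\CX}$ is globally generated.

\begin{lem}\label{lem-free}
For $e\in\{2,3\}$, there is a free $k$-morphism $f_e\colon\BP^1\to\CX$ such that $\pi(f_e(x))=x^e$.
\end{lem}

\begin{proof}
After the substitution $t=x^e$, the variety $X$ has a $k(x)$-point, so it contains $\BA^d_{k(x)}$ as an open subset. This gives a dominant rational map
\[
\Phi\colon\BA^d_k\times\BP^1\dashrightarrow\CX,\qquad \pi(\Phi(a,x))=x^e.
\]
Its indeterminacy locus has dimension at most $d-1$. Hence $\Phi$ is a morphism on $U\times\BP^1$ for some dense open subset $U\subset\BA^d_k$. In characteristic zero, a general member of a dominant family of rational curves is free \cite[II.3.10]{Ko96}. Since $k$ is infinite, we can take $f_e=\Phi(a,-)$ for a suitable $a\in U(k)$.
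\end{proof}

\begin{prop}\label{prop-comb}
Assume that $k$ is large. For every $n\geq2$, there is a $k$-morphism $h\colon\BP^1\to\CX$ such that $\pi\circ h$ has degree $n$.
\end{prop}

\begin{proof}
Write $n=e_1+\dots+e_r$ with $e_i\in\{2,3\}$, and choose distinct $a_1,\dots,a_r\in k$. The points $f_2(1)$ and $f_3(1)$ belong to $Y(k)$, so they lie in a common open cell $\BA^d_k$. Polynomial interpolation gives a $k$-morphism $g\colon\BP^1\to Y$ with $g(a_i)=f_{e_i}(1)$ for all $i$.

The bundle $T_Y$ is globally generated, and the normal bundle of the fibre $Y$ in $\CX$ is trivial. Hence $H^1(\BP^1,g^*T_{\CX})=0$.

Let $\mathcal C\to\BA^1$ be the blow-up of $\BP^1\times\BA^1$ at the points $(a_i,0)$. Its fibre $\mathcal C_0$ consists of a copy of $\BP^1$ with an exceptional curve $R_i$ attached at each $a_i$. Identify $R_i$ with $\BP^1$ so that the node is the point $1$. Then $g$ and the $f_{e_i}$ glue to a $k$-morphism $f\colon\mathcal C_0\to\CX$. The exact sequence
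\[
0\to\bigoplus_{i=1}^r (f_{e_i}^*T_{\CX})(-1)\to f^*T_{\CX}\to g^*T_{\CX}\to0
\]
and Lemma \ref{lem-free} give $H^1(\mathcal C_0,f^*T_{\CX})=0$.

By \cite[II.1.7]{Ko96}, the scheme $\Hom_{\BA^1}(\mathcal C,\CX\times\BA^1)$ is smooth over $\BA^1$ at the $k$-point $[f]$. Let $W$ be a connected open neighbourhood of $[f]$ that is smooth over $\BA^1$. It dominates $\BA^1$, and $W(k)$ is Zariski dense in $W$ because $k$ is large.

Choose a point of $W(k)$ lying over a nonzero point of $\BA^1$. It defines a $k$-morphism $h\colon\BP^1\to\CX$. The degree of the pullback of $\pi^*\CO(1)$ is constant on $W$, and at $[f]$ it equals $e_1+\dots+e_r=n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-2}]
For (2), take $h$ as in Proposition \ref{prop-comb} and put $\varphi=\pi\circ h$. The generic point of the source of $h$ gives a point of $X$ over $k(x)$, which has degree $n$ over $k(t)$.

For (1), we use a standard argument; compare \cite[\S7]{GLL13}. By Bertini's theorem, there is a smooth projective geometrically integral curve $D\subset X$ through a closed point of degree $2$ and a closed point of degree $3$. Thus $D$ has a divisor of degree one. For $n\geq2g(D)+1$, it has a very ample line bundle of degree $n$, and hence a morphism $D\to\BP^1$ of degree $n$. The field $k(t)$ is Hilbertian, so some fibre is a closed point of degree $n$. The group $G$ is isotropic over its residue field.
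\end{proof}

\begin{rem}\label{rem-div}
Over $k((t))$, the valuations of reduced norms from $Q$ are even, and those from $A$ are divisible by $3$. Reduced norms are preserved by norms of finite extensions. Therefore $C(Q,t^{\pm1})$ remains a division algebra in extensions of odd degree, and $J(A,t^{\pm1})$ remains one in extensions of degree prime to $3$. This holds both over $k(t)$ and over $k((t))$. In particular, when $n$ is prime to $6$, the extensions of Theorem \ref{thm-2} make $G$ isotropic although both algebras remain division algebras.
\end{rem}

\section{Proof of Theorem \ref{thm-3}}\label{sec5}

In this section $k$ is a $p$-adic field and $F=k((t))$.

Let $\mathbf M$ be a split, simply connected, almost simple $k$-group. Let $i$ be a vertex of its extended Dynkin diagram. Let $m$ be its coefficient in the highest root, with $m=1$ for the extra vertex. The corresponding fundamental coweight, taken to be zero for the extra vertex, restricts to a homomorphism $\lambda_i\colon\mu_m\to\mathbf M^{\mathrm{ad}}$.

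The group $\mathbf H_i=Z_{\mathbf M}(\lambda_i)$ is split semisimple, and its diagram is the extended diagram with $i$ deleted. Its fundamental group is $\mu_{m'}$, where $m'$ is the coefficient at $i$ of the coroot of the highest root. The integer $m'$ divides $m$, with equality in the simply laced case.

We use two classical results.

\begin{itemize}
\item[(BT)] \cite[\S3]{BT87}. Every strongly inner form of $\mathbf M$ over $F$ is isomorphic to $({}^\xi\mathbf M)(\lambda_i^{\pm1},t)$, for some vertex $i$ and some $\xi\in H^1(k,\mathbf H_i)$.
\item[(K)] \cite{Kn65}. Let $\mathbf H$ be a semisimple $k$-group with fundamental group $\mu$. The boundary map $H^1(k,\mathbf H)\to H^2(k,\mu)$ is bijective. An anisotropic semisimple $k$-group of inner type is isogenous to a product of groups $\SL_1(D_j)$, with $D_j$ central division algebras over $k$.
\end{itemize}

To obtain (BT) in this form, note that the torsor splits over the maximal unramified extension of $F$. The twisted Galois action on the building preserves types, so it fixes a vertex $x_i$, which we may take in the standard alcove. The torsor then comes from the reductive quotient $\mathbf H_i$ of the parahoric subgroup at $x_i$. Conjugation by the fractional power $t^{x_i}$ gives the stated description.

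\begin{lem}\label{lem-primepower}
Let $M=({}^\xi\mathbf M)(\lambda_i^{\pm1},t)$ be anisotropic over $F$. If $m$ is a power of a prime $\ell$, then $M$ remains anisotropic over every finite extension of $F$ of degree prime to $\ell$.
\end{lem}

\begin{proof}
The group $H={}^\xi\mathbf H_i$ is anisotropic over $k$, because $H_F\subset M$. By (K), it is isogenous to a product of groups $\SL_1(D_j)$. The classes $[D_j]$ are multiples of the image of $\xi$ in $H^2(k,\mu_{m'})$. So each $D_j$ has $\ell$-power exponent, and hence $\ell$-power degree.

Write the given extension as $F'=k'((t'))$, with $t=ut'^e$ and $u\in k'^\times$. Both $e$ and $[k':k]$ are prime to $\ell$. The $D_j$ remain division algebras over $k'$, so $H_{k'}$ is anisotropic.

Let $M_0'$ be the twist of $({}^\xi\mathbf M)_{k'}$, through $\lambda_i^{\pm1}$, by the $\mu_m$-torsor of $m$-th roots of $u$. Then
\[
M_{F'}\cong M_0'(\lambda_i^{\pm e},t').
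\]
Since $e$ is prime to $m$, the homomorphisms $\lambda_i$ and $\lambda_i^{\pm e}$ have the same image. Its centralizer in $M_0'$ is $H_{k'}$. Lemma \ref{lem-anis} now shows that $M_{F'}$ is anisotropic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-3}]
The ``if'' part follows from the proof of Theorem \ref{thm-1}, applied to $\lambda$ and to $\lambda^{-1}$.

Conversely, assume that $X_\Theta$ has a zero-cycle of degree one and no $F$-point. Then $\Theta$ contains a vertex that is not distinguished. This vertex belongs to an almost simple factor $M$ of the semisimple anisotropic kernel of $G$. The group $M$ is isotropic over every field over which $X_\Theta$ has a point.

The group $M$ is again strongly inner. Indeed, the torsor defining $G$ reduces to the split Levi subgroup that corresponds to a minimal parabolic subgroup of $G$. By Hilbert's Theorem 90, it reduces further to the derived group of this Levi subgroup, which is simply connected.

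Apply (BT) to $M$. For every prime $\ell$, the variety $X_\Theta$ has a closed point of degree prime to $\ell$. By Lemma \ref{lem-primepower}, the coefficient $m$ is neither $1$ nor a prime power. The coefficients of the highest root are at most $4$ outside type $E_8$, and in type $E_8$ they are
\[
2,\ 3,\ 4,\ 6,\ 5,\ 4,\ 3,\ 2.
\]
Hence $M=G$ is of type $E_8$, $i=4$ and $m=6$.

The group ${}^\xi\mathbf H_4$ is anisotropic, so its factor of type $A_5$ comes from a division algebra of degree $6$. Thus the image of $\xi$ in $H^2(k,\mu_6)\cong\BZ/6$ has order $6$. By (K), there are exactly two such classes $\xi$.

Let $Q$ be the quaternion division algebra over $k$, and let $A$ be either of the two central division algebras of degree $3$. The construction in Proposition \ref{prop-cent} produces two classes in $H^1(k,\mathbf H_4)$ with anisotropic twist. They are distinct, because their images in $H^1(k,\PGL_3)$ are distinct. So they are the two classes above. Moreover, $\lambda$ and $\lambda_4$ are both isomorphisms from $\mu_6$ onto the centre of $\mathbf H_4$, so they agree up to inversion. It follows that $G\cong G(Q,A,t^{\pm1})$.

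It remains to bound $\Theta$. Choose an extension $F'/F$ of degree prime to $3$ with $X_\Theta(F')\neq\emptyset$, and put $F''=F'(t^{1/2})$. Over $F''$, the algebra $C(Q,t^{\pm1})$ is split. The algebra $J(A,t^{\pm1})$ is still a division algebra by Remark \ref{rem-div}. By Lemma \ref{lem-iso}, the only distinguished vertices over $F''$ are $7$ and $8$. Hence $\Theta\subset\{7,8\}$.
\end{proof}

\begin{thebibliography}{KMRT}

\bibitem[BL90]{BL90} E. Bayer-Fluckiger and H. W. Lenstra, \emph{Forms in odd degree extensions and self-dual normal bases}, Amer. J. Math. 112 (1990).

\bibitem[BT87]{BT87} F. Bruhat and J. Tits, \emph{Groupes alg\'ebriques sur un corps local. Chapitre III. Compl\'ements et applications \`a la cohomologie galoisienne}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 34 (1987).

\bibitem[DCG17]{DCG17} C. De Clercq and S. Garibaldi, \emph{Tits $p$-indexes of semisimple algebraic groups}, J. Lond. Math. Soc. 95 (2017).

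\bibitem[Fl04]{Fl04} M. Florence, \emph{Z\'ero-cycles de degr\'e un sur les espaces homog\`enes}, Int. Math. Res. Not. (2004).

\bibitem[GLL13]{GLL13} O. Gabber, Q. Liu and D. Lorenzini, \emph{The index of an algebraic variety}, Invent. Math. 192 (2013).

\bibitem[GP13]{GP13} P. Gille and A. Pianzola, \emph{Torsors, reductive group schemes and extended affine Lie algebras}, Mem. Amer. Math. Soc. 226 (2013).

\bibitem[Ka13]{Ka13} N. Karpenko, \emph{Isotropy of orthogonal involutions}, with an appendix by J.-P. Tignol, Amer. J. Math. 135 (2013).

\bibitem[KMRT]{KMRT} M.-A. Knus, A. Merkurjev, M. Rost and J.-P. Tignol, \emph{The book of involutions}, Amer. Math. Soc. Colloq. Publ. 44, 1998.

\bibitem[Kn65]{Kn65} M. Kneser, \emph{Galois-Kohomologie halbeinfacher algebraischer Gruppen \"uber $\mathfrak p$-adischen K\"orpern I, II}, Math. Z. 88 and 89 (1965).

\bibitem[Ko96]{Ko96} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

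\bibitem[Ko99]{Ko99} J. Koll\'ar, \emph{Rationally connected varieties over local fields}, Ann. of Math. 150 (1999).

\bibitem[Pa05]{Pa05} R. Parimala, \emph{Homogeneous varieties---zero-cycles of degree one versus rational points}, Asian J. Math. 9 (2005).

\bibitem[Po96]{Po96} F. Pop, \emph{Embedding problems over large fields}, Ann. of Math. 144 (1996).

\bibitem[PSS01]{PSS01} R. Parimala, R. Sridharan and V. Suresh, \emph{Hermitian analogue of a theorem of Springer}, J. Algebra 243 (2001).

\bibitem[Se95]{Se95} J.-P. Serre, \emph{Cohomologie galoisienne: progr\`es et probl\`emes}, S\'eminaire Bourbaki, Exp. 783, Ast\'erisque 227 (1995).

\bibitem[Sp52]{Sp52} T. A. Springer, \emph{Sur les formes quadratiques d'indice z\'ero}, C. R. Acad. Sci. Paris 234 (1952).

\bibitem[Ti66a]{Ti66a} J. Tits, \emph{Alg\`ebres alternatives, alg\`ebres de Jordan et alg\`ebres de Lie exceptionnelles. I. Construction}, Indag. Math. 28 (1966).

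\bibitem[Ti66b]{Ti66b} J. Tits, \emph{Classification of algebraic semisimple groups}, Proc. Sympos. Pure Math. 9, Amer. Math. Soc., 1966.

\bibitem[Ti71]{Ti71} J. Tits, \emph{Repr\'esentations lin\'eaires irr\'eductibles d'un groupe r\'eductif sur un corps quelconque}, J. reine angew. Math. 247 (1971).

\bibitem[Ti90]{Ti90} J. Tits, \emph{Strongly inner anisotropic forms of simple algebraic groups}, J. Algebra 131 (1990).

\bibitem[Ve69]{Ve69} B. Ju. Veisfeiler, \emph{Certain properties of singular semisimple algebraic groups over nonclosed fields}, Trudy Moskov. Mat. Ob\v s\v c. 20 (1969).

\end{thebibliography}
\end{document}
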